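\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Non-uniqueness with bounded vorticity]{An example of non-uniqueness for planar Euler flows with bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q31, 76B03. Secondary: 35A02, 35B27}
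\keywords{Euler equations; Yudovich solution; non-uniqueness; porous domain}

\begin{document}

\begin{abstract}
We construct a bounded planar domain in which the incompressible Euler equations, with no external force, have two solutions with bounded vorticity and the same initial velocity. Thus Yudovich's uniqueness theorem does not extend to arbitrary domains. The domain is a porous disk, whose boundary has finite length and is smooth except at the one point where the holes accumulate. Both solutions conserve energy, and have H\"older continuous velocity and continuous vorticity up to the boundary.
\end{abstract}

\maketitle

\section*{Introduction}

The velocity $u$ of an ideal incompressible fluid in a bounded, connected open set $\Omega\subset\R^2$ obeys the Euler equations
\begin{equation}\tag{E}\label{E}
\de_tu+u\cdot\nabla u+\nabla\Pi=0,\quad \dv u=0\quad\text{in }\Omega,\qquad u\cdot\nu=0\quad\text{on }\de\Omega .
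\end{equation}
When $\de\Omega$ is smooth, classical solutions exist for all times \cite{Wol,Kato}. Moreover, Yudovich \cite{Yud} proved existence and uniqueness in the class of weak solutions such that
\begin{equation}\tag{Y}\label{Y}
\omega:=\curl u\in L^\infty .
\end{equation}
Without \eqref{Y} uniqueness may fail. This was shown by Vishik \cite{Vis} for $\omega\in L^p$, $2<p<\infty$, in the presence of a force, and by Bru\`e, Colombo and Kumar \cite{BCK} without force, for $p$ close to $1$.

The existence part of Yudovich's theorem needs almost no regularity of $\de\Omega$, see Taylor \cite{Tay} and G\'erard-Varet and Lacave \cite{GVL}. The uniqueness part rests on the Calder\'on--Zygmund inequality up to the boundary for all large exponents, and has been much harder to extend. It holds in domains with acute or right corners \cite{BDT,LMW,DT}. In rougher domains the results known to us restrict the initial vorticity, typically by asking it to be constant near the boundary. We refer to Lacave \cite{Lac}, Lacave and Zlato\v s \cite{LZ}, Han and Zlato\v s \cite{HZ1,HZ2}, and Agrawal and Nahmod \cite{AN1,AN2}.

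These works leave open whether any assumption on the domain is needed: does \eqref{Y} imply uniqueness for \eqref{E} in every bounded planar domain? To the best of our knowledge, no counterexample has been given in any domain. We show that the answer is negative. In Section \ref{sec:domain} we remove from a disk a sequence of disjoint smooth holes, of finite total perimeter, which accumulate only at the center. In Section \ref{sec:two} we find in this domain two solutions of \eqref{E} that start from the same velocity and separate immediately (Theorem \ref{thm:main}). Their vorticities are continuous up to the boundary and are carried by particle trajectories that never meet it. Given any $2<p<\infty$, the example can be arranged so that both velocities are bounded in $W^{1,p}$ and in $C^{0,1-2/p}$. Our domain is infinitely connected, and we do not settle the question for simply connected ones.

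The geometric scheme comes from Leonardi and Saracco \cite[Section 3]{LS}, who used it for the Cheeger problem. They perforate a disk by infinitely many generations of holes, more and more numerous but shrinking so fast that the boundary keeps a finite length. The separation of scales then lets them argue near one generation at a time. In their example the rate of decay is chosen so that the holes are harmless. Here we choose it so that each generation is almost invisible to the flow around the previous one, but can still be detected by its holes.

More precisely, the holes of generation $k$ form a comb of thin plates, separated by lanes in which the fluid is alternately slow and fast. Upstream of the comb we place thin filaments of vorticity. In the first solution they all enter slow lanes. If the filaments of generation $k+1$ take fast lanes instead, the velocity that they induce changes slightly. This moves the filaments of generation $k$ sideways by one lane, so that they take fast lanes too. The times needed by the successive generations are summable, and so the chain reaction can start ``from $k=\infty$'' with no perturbation at all. The idea that errors may climb from infinitely small scales in finite time goes back to Lorenz \cite{Lor}. It underlies Depauw's example for the linear transport equation \cite{Dep}. A cascade of rescaled gates was used by Tao \cite{Tao} to produce blow-up in an averaged Navier--Stokes equation.

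\section{Preliminaries}

We write $\zeta=(x,y)=x+iy$ and $e_1=(1,0)$. The open disk of center $\zeta$ and radius $r$ is $B_r(\zeta)$, and $B_r=B_r(0)$. We set $\nabla^\perp\psi=(\de_y\psi,-\de_x\psi)$, so that $\curl\nabla^\perp\psi=-\Delta\psi$. As usual, $L^2_\sigma(\Omega)$ is the closure in $L^2$ of the divergence-free fields of $C_c^\infty(\Omega;\R^2)$. Membership in this space is the weak form of the last two conditions in \eqref{E}.

\begin{defin}[Yudovich solution]
A field $u\in C([0,1];L^2_\sigma(\Omega))$ is a \emph{Yudovich solution} if $\curl u\in L^\infty((0,1)\times\Omega)$ and
\begin{equation}\label{eq:weak}
\int_\Omega (u(t)-u(0))\cdot w=\int_0^t\!\!\int_\Omega u\otimes u:\nabla w
\end{equation}
for all $t\in[0,1]$ and all divergence-free $w\in C^\infty_c(\Omega;\R^2)$.
\end{defin}

The field $w$ is allowed to wind around the holes. Hence \eqref{eq:weak} includes the conservation of the circulation around each of them.

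We shall use the following classical facts, for which see \cite[Theorems 8.25 and 9.13]{GT}, \cite{Kato} and \cite[Chapter 2]{MP}. A field is \emph{log-Lipschitz} if it has modulus of continuity $Cr(1+|\log r|)$.

\begin{prop}[Elliptic estimates]\label{prop:ell}
Let $G\subset\R^2$ be open and $v\in H^1(G\cap B_2)$.
\begin{itemize}
\item[(i)] If $-\Delta v=g-\dv F$ in $G\cap B_2$ and $|v|\le M$ on $\de G\cap B_2$, then
\[
\sup_{G\cap B_1}|v|\le C\big(M+\|v\|_{L^2}+\|g\|_\infty+\|F\|_\infty\big),
\]
with $C$ independent of $G$.
\item[(ii)] Let $\de G\cap B_2$ be smooth and $v$ be locally constant on it. Then the $L^\infty$, $W^{1,p}$ and log-Lipschitz norms of $\nabla v$ in $G\cap B_1$ are at most $C(\osc v+\|\Delta v\|_\infty)$. Here $C$ depends only on $p<\infty$ and on the size and the $C^3$ bounds of the charts of $\de G$.
\end{itemize}
\end{prop}

\begin{prop}[Flows]\label{prop:flow}
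Let $b(t,\zeta)$ be a continuous field on $[0,1]\times\overline G$. Assume that, in the region under consideration, $\de G$ is smooth, $b$ is tangent to it and uniformly log-Lipschitz in $\zeta$, and $\dv(Jb)=0$ for a smooth $J(\zeta)>0$. As long as they stay in that region, the trajectories of $b$ issued from $G$ are unique and do not reach $\de G$. The flow is H\"older continuous and preserves the measure $J\,d\zeta$. Uniform convergence of such fields, with a common log-Lipschitz bound, implies uniform convergence of the flows.
\end{prop}

\section{A disk with generations of holes shrinking to its center}\label{sec:domain}

In this section we define the domain and build a large family of solutions in it. Fix $2<p<\infty$. The construction depends on three parameters $\theta\in(0,1)$, $L$ and $H>0$, to be chosen in Section \ref{sec:two}. For now we only require
\begin{equation}\label{eq:L}
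L\ge20,\qquad e^{-L/(2p)}<\theta^2/2 .
\end{equation}
We let $D=L-1$ and, for $k\ge1$,
\[
x_k=-kL,\qquad t_k=\theta^k,\qquad a_k=2^{-k},\qquad U_k=e^{-kL/2}/t_k,\qquad \alpha_k=a_kt_k .
\]
In generation $k$, the numbers $t_k$, $a_k$ and $U_k$ will be the sizes of time, vorticity and stream function. Let $N_k$ be the least even integer not smaller than $\max\{100,\pi/(H\alpha_k)\}$, and set $h_k=\pi/N_k$. Then
\begin{equation}\label{eq:halpha}
h_k/\alpha_k\to H\qquad\text{as }k\to\infty .
\end{equation}
Constants $C,c>0$ may depend on $p,\theta,L,H$, but not on $k$ or on the vorticity.

It is convenient to work in the half-strip $S=(-\infty,0)\times(0,\pi)$. The conformal map $z=4e^{\zeta/4}$ sends $S$ onto the sector $\{0<|z|<4,\ 0<\arg z<\pi/4\}$, with Jacobian
\[
J=e^{x/2}.
\]
The $k$-th \emph{comb} is the rectangle $C_k=[x_k,x_k+1]\times[0,\pi]$. For $1\le j<N_k$ we set
\[
I_{k,j}=\begin{cases}[\,jh_k,\ (j+\frac14)h_k\,]&\text{if $j$ is odd,}\\[2pt] [\,(j-\frac14)h_k,\ jh_k\,]&\text{if $j$ is even.}\end{cases}
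\]
The \emph{plate} $T_{k,j}$ is the smooth closed convex set obtained from $[x_k,x_k+1]\times I_{k,j}$ by rounding each corner within distance $h_k/16$, using one fixed profile scaled by $h_k$. The region between $T_{k,j}$ and $T_{k,j+1}$ is the $j$-th \emph{lane}. It is centered at height $(j+\frac12)h_k$ and has width $h_k/\sigma$, where $\sigma=1$ if $j$ is even and $\sigma=2$ if $j$ is odd. We call $\sigma$ the \emph{type} of the lane. Finally, we set
\begin{gather*}
G=S\setminus\bigcup_{k,j}T_{k,j},\qquad R_k=\{\zeta\in G:\ -4\le x-x_k\le5\},\\
\Sigma_k=\{\zeta\in S:\ |x-x_k|\le L\}.
\end{gather*}

We map the plates into the sector and reflect them repeatedly across the rays $\arg z\in\frac\pi4\mathbb Z$. The sets so obtained are the \emph{holes}, and our domain is
\begin{equation}\label{eq:Omega}
\Omega=B_4\setminus\Big(\{0\}\cup\bigcup\text{holes}\Big).
\end{equation}

\begin{prop}
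The set $\Omega$ is open and connected, its boundary is smooth away from the origin, and $\mathcal H^1(\de\Omega)<\infty$.
\end{prop}

\begin{proof}
The holes are disjoint smooth closed topological disks, and accumulate only at $0$. This gives all claims but the last. The holes of generation $k$ have total perimeter at most $CN_ke^{-kL/4}\le C(2e^{-L/4}/\theta)^k$, which is summable by \eqref{eq:L}.
\end{proof}

Stream functions will belong to the space
\[
\V=\{\chi\in H^1_0(S):\ \chi\text{ is constant on each plate}\}.
\]
We start with a steady irrotational flow. Let $f$ be the continuous function on $(-\infty,0]$ that equals $U_k$ on $[x_k,x_k+1]$, solves $f''=f$ off these intervals, and vanishes at $0$. Set
\[
\bar\psi=f(x)\sin y\in H^1_0(S).
\]
Let $\psi_0\in\V$ minimize the Dirichlet integral under the conditions
\[
\psi_0=U_k\sin(jh_k)\quad\text{on }T_{k,j}.
\]
These can be met with $|\nabla\psi_0|\le CU_k$ in $\Sigma_k$, and $\sum U_k^2<\infty$. So the minimizer exists, and it is harmonic in $G$.

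\begin{lem}\label{lem:base}
We have $|\psi_0-\bar\psi|\le Ch_kU_k$ in $\Sigma_k$. Moreover, $\psi_0<U_k/8$ on the two vertical sides of $R_k$.
\end{lem}

\begin{proof}
At distance $\xi\in[0,D]$ from $C_k$ we have
\begin{equation}\label{eq:f}
f=U_k\,\frac{\sinh(D-\xi)+r\sinh\xi}{\sinh D},
\end{equation}
where $r$ is $U_{k\pm1}/U_k$ or $0$. Thus $0\le r\le e^{L/2}<\cosh D$, and $f$ decreases as one leaves a comb. It follows that $\bar\psi$ is superharmonic in $S$. On the plates $0\le\psi_0\le2\bar\psi$, so the same holds in $S$. Since $L\ge20$, formula \eqref{eq:f} gives $f<U_k/16$ at $\xi=4$. This proves the second claim.

Let $M$ be the maximum of $|\psi_0-\bar\psi|$ on $C_k$, attained at $\zeta_0$, and write $h=h_k$. On the plates and on $\de S$ this difference is at most $ChU_k$, so we may assume $\zeta_0\in G$. The maximum principle in the two rectangles of unit length adjacent to $C_k$ gives there
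\[
|\psi_0-\bar\psi|\le M+CU_k\dist(\cdot,C_k).
\]
Hence the harmonic function $\psi_0-\bar\psi(\zeta_0)$ is bounded by $M+ChU_k$ in $G\cap B_{4h}(\zeta_0)$, and by $ChU_k$ on $\de G\cap B_{4h}(\zeta_0)$. Some plate joins $B_{2h}(\zeta_0)$ to $\de B_{4h}(\zeta_0)$. By Beurling's projection theorem \cite[Chapter III]{GM}, $\de G$ has harmonic measure at least $c$ in $G\cap B_{4h}(\zeta_0)$, seen from $\zeta_0$. Therefore $M\le(1-c)M+ChU_k$, that is, $M\le ChU_k$. Between the combs we conclude by the maximum principle.
\end{proof}

We denote by $\hat x$ a Lipschitz function of $x$ with derivative $0$ on the intervals $[x_k,x_k+1]$ and $1$ elsewhere. In this variable the combs collapse to points, at distance $D$ from one another.

\begin{lem}\label{lem:green}
Let $(m_k)$ be one of the two sequences $(\alpha_kU_k)$ and $(a_kU_k)$. Let $|g|+|F|\le\sum_km_k\mathbf 1_{R_k}$, and let $\phi\in\V$ solve
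\[
\int_S\nabla\phi\cdot\nabla\chi=\int_S(g\chi+F\cdot\nabla\chi)\qquad\forall\,\chi\in\V .
\]
Then $\|\nabla\phi\|_{L^2(\Sigma_k)}+\|\phi\|_{L^\infty(\Sigma_k)}\le Cm_k$.
\end{lem}

\begin{proof}
We use Agmon's exponential weights. Let $\Phi=-\frac34|\hat x-\hat x(x_k)|$ and $v=e^\Phi\phi$. As $\Phi$ is constant on each comb, we may take $\chi=e^{2\Phi}\phi$. Since $\int v^2\le\int|\de_yv|^2$, we find
\[
\tfrac7{16}\int|\nabla v|^2\le\int\big(|\nabla v|^2-|\nabla\Phi|^2v^2\big)\le C\,\big\|e^\Phi(|g|+|F|)\big\|_{L^2}\|\nabla v\|_{L^2}.
\]
By \eqref{eq:L},
\begin{equation}\label{eq:ratio}
1<m_l/m_{l+1}\le2e^{L/2}<e^{3D/4},
\end{equation}
so the weighted norm of the data is at most $Cm_k$. This bounds $\phi$ in $H^1$ on $\{|x-x_k|\le3L\}$. Integrating $\de_y\phi$ along vertical segments, we see that $|\phi|\le Cm_k$ on the plates of $C_k$ and of the neighboring combs. Proposition \ref{prop:ell}(i) now gives the $L^\infty$ bound.
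\end{proof}

We shall only consider vorticities of the form
\begin{equation}\label{eq:class}
\omega=\sum_k\omega_k,\qquad 0\le\omega_k\le a_k\mathbf 1_{R_k}.
\end{equation}
To such an $\omega$ we associate the \emph{potential} $\phi\in\V$, the stream function $\Psi$ and the field $b$ defined by
\begin{equation}\label{eq:BS}
\int_S\nabla\phi\cdot\nabla\chi=\int_S\omega\chi J\quad\forall\,\chi\in\V,\qquad \Psi=\psi_0+\phi,\qquad b=J^{-1}\nabla^\perp\Psi .
\end{equation}
The field $b$ is the fluid velocity, read in the variable $\zeta$. By Lemma \ref{lem:green},
\begin{equation}\label{eq:phi}
\|\nabla\phi\|_{L^2(\Sigma_k)}+\|\phi\|_{L^\infty(\Sigma_k)}\le C\alpha_kU_k .
\end{equation}

\begin{lem}\label{lem:vel}
There is a constant $\Lambda$ such that the following hold for every $\omega$ as in \eqref{eq:class}, with $h=h_k$.
\begin{itemize}
\item[(i)] In $G\cap\Sigma_k$ we have
\begin{gather*}
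|\nabla\psi_0|+|\nabla\Psi|\le\Lambda U_k,\qquad \|\nabla^2\Psi\|_{L^p}\le CU_k/h,\\
[\nabla\Psi]_{C^{0,1-2/p}}\le CU_kh^{2/p-1},
\end{gather*}
and $\nabla\Psi$ is log-Lipschitz, with a constant that depends on $k$ but not on $\omega$.
\item[(ii)] In a lane of $C_k$, let $\ell(y)$ be the affine function that agrees with $\psi_0$ on the two walls. At distance $d\ge2h$ from the ends of the lane,
\begin{gather*}
h^{-1}|\psi_0-\ell|+|\nabla(\psi_0-\ell)|\le CU_ke^{-cd/h},\\
|\de_x\phi|\le C\alpha_kU_k\big(h+h^{-1}e^{-cd/h}\big),\\
|\de_y\phi|\le C\alpha_kU_k\big(h^{-1/2}+h^{-1}e^{-cd/h}\big).
\end{gather*}
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{lem:base}, \eqref{eq:halpha} and \eqref{eq:phi}, both $\psi_0$ and $\Psi$ oscillate by at most $ChU_k$ on disks of radius $2h$. Also $|\Delta\Psi|\le C\alpha_kU_k$ in $G$. At scale $h$ the plates are uniformly smooth, and $\de S$ is removed by odd reflection. So (i) follows from Proposition \ref{prop:ell}(ii), rescaled by $h$.

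Let $v$ vanish on the two walls of the straight part of a lane. We compare it with the sum of a parabola in $y$ and of multiples of $e^{\pm x/h}\cos((y-y_0)/h)$, where $y_0$ is the central height. Together with Proposition \ref{prop:ell}(ii), this gives
\[
|v|+h|\nabla v|\le C\big(h^2\|\Delta v\|_\infty+e^{-cd/h}\|v\|_\infty\big).
\]
We apply this to $\psi_0-\ell$, which is $O(hU_k)$, and to $\phi$ minus its own affine interpolant.By the Cauchy--Schwarz inequality, the slope of the latter is at most $Ch^{-1/2}\|\nabla\phi\|_{L^2(C_k)}$. With \eqref{eq:phi}, this proves (ii).
\end{proof}

Let $\K$ be the set of time-dependent vorticities on $[0,1]$ that satisfy \eqref{eq:class} and, for each $k$,
\[
\de_t(J\omega_k)+\dv F_k=0\ \text{ in }(0,1)\times\R^2,\quad\text{for some } F_k\text{ with }|F_k|\le\Lambda a_kU_k\mathbf 1_{R_k}.
\]
This is a convex, weakly-$*$ compact and metrizable subset of $L^\infty((0,1)\times S)$. We always take the representative that is weakly-$*$ continuous in time. Convergence in $\K$ then implies weak-$*$ convergence at every time. Lemma \ref{lem:green}, applied with $g=0$ and $m_k=a_kU_k$, shows that for $\omega\in\K$
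\begin{equation}\label{eq:time}
|\phi(t,\zeta)-\phi(t',\zeta)|\le Ca_kU_k|t-t'|\qquad\forall\,\zeta\in\Sigma_k .
\end{equation}

\begin{defin}
We call $\omega\in\K$ a \emph{Lagrangian solution} if, for every $k$, we have $\omega_k(0)\in C_c(G)$, the trajectories of $b$ issued from $\spt\omega_k(0)$ stay in $R_k$, and $\omega_k(t)$ is obtained by transporting $\omega_k(0)$ along them.
\end{defin}

The next result lets us prescribe each generation at a time of its own. This is how the filaments will be aimed at the right lanes.

\begin{prop}\label{prop:exist}
There is $k_*$ with the following property. Let $s_k\in[0,1]$, and let $\eta_k\in C_c(G)$ satisfy
\[
0\le\eta_k\le a_k,\qquad\spt\eta_k\subset R_k\cap\{\psi_0\ge U_k/4\},\qquad\eta_k=0\ \text{ for }k<k_* .
\]
Then there is a Lagrangian solution with $\omega_k(s_k)=\eta_k$ for all $k$. Along the trajectories that carry $\omega_k$, the function $\psi_0$ varies by at most $U_k/8$.
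\end{prop}

\begin{proof}
Take any $\omega\in\K$, and a trajectory $\zeta(t)$ of the associated field $b$ with $\zeta(s_k)\in\spt\eta_k$. Since $b\cdot\nabla\Psi=0$, estimate \eqref{eq:time} shows that $\Psi(t,\zeta(t))$ has Lipschitz constant at most $Ca_kU_k$ while $\zeta(t)\in R_k$. By \eqref{eq:phi}, $\psi_0(\zeta(t))$ varies by at most $Ca_kU_k$ during that time. This is less than $U_k/8$ for $k\ge k_*$. By Lemma \ref{lem:base} the trajectory cannot reach the vertical sides of $R_k$, hence it stays in $R_k$ on the whole of $[0,1]$.

Let $(\mathcal T\omega)_k$ be the function obtained by transporting $\eta_k$ along these trajectories, forward and backward from time $s_k$. It solves the continuity equation with $F_k=(\mathcal T\omega)_k\nabla^\perp\Psi$, so $\mathcal T\omega\in\K$ by Lemma \ref{lem:vel}(i).

Suppose that $\omega^n\to\omega$ in $\K$. By \eqref{eq:time}, Lemma \ref{lem:vel}(i) and the Arzel\`a--Ascoli theorem, the associated fields converge uniformly on each $[0,1]\times R_k$. By Proposition \ref{prop:flow}, so do the flows. Thus $\mathcal T$ is continuous, and the Schauder--Tychonoff theorem provides a fixed point.
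\end{proof}

\begin{prop}\label{prop:euler}
Let $\omega$ be a Lagrangian solution. Transfer $\Psi$ and $\omega$ to the sector, extend them to $B_4$ by odd reflections, and let $u=\nabla_z^\perp\Psi$. Then $u$ is a Yudovich solution in $\Omega$ with constant energy. Its vorticity is $\omega$, which is continuous on $[0,1]\times\overline\Omega$. Moreover, $u(t)$ is bounded in $W^{1,p}(\Omega)\cap C^{0,1-2/p}(\overline\Omega)$.
\end{prop}

\begin{proof}
By \eqref{eq:BS} and conformal invariance, $\curl u=\omega$ in $\Omega$. Each $\omega_k$ is continuous and $a_k\to0$, so $\omega$ is continuous up to the boundary.

On the image of $\Sigma_k$, $|z|$ is comparable with $\rho_k=e^{-kL/4}$, and $U_k=\rho_k^2/t_k$. There, Lemma \ref{lem:vel}(i) gives
\[
|u|\le C\frac{\rho_k}{t_k},\qquad [u]_{C^{0,1-2/p}}+\|\nabla u\|_{L^p}\le C\frac{\rho_k^{2/p}}{t_kh_k}.
\]
By \eqref{eq:L} the last quantity decays geometrically, and $|u|\le C|z|^{1-2/p}$. The stated bounds follow.

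Multiplying $\Psi$ by cut-off functions of $\hat x$, we approximate it in $\V$ by functions with bounded support. These meet only finitely many smooth plates, so they are in turn limits of smooth functions that are locally constant near $\de G$. Hence $u(t)\in L^2_\sigma(\Omega)$.

Since $\de_t(J\omega)+\dv(\omega\nabla^\perp\Psi)=0$, the map $t\mapsto\Psi(t)\in\V$ is Lipschitz, and for almost every $t$
\begin{equation}\label{eq:evol}
\int_S\nabla\de_t\Psi\cdot\nabla\chi=\int_S\omega\,\nabla^\perp\Psi\cdot\nabla\chi\qquad\forall\,\chi\in\V .
\end{equation}
The choice $\chi=\Psi(t)$ shows that the energy is constant. Finally, any test field in \eqref{eq:weak} has the form $w=\nabla^\perp\chi$, with $\chi\in C_c^\infty(B_4)$ constant on each hole. The alternating sum of the eight reflected copies of $\chi$, read in $S$, belongs to $\V$. So \eqref{eq:evol} gives
\[
\frac d{dt}\int_\Omega u\cdot w=\int_\Omega\omega\,u\cdot\nabla\chi=-\int_\Omega(u\cdot\nabla u)\cdot w=\int_\Omega u\otimes u:\nabla w,
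\]
where we used the identity $u\cdot\nabla u=\frac12\nabla|u|^2+\omega\,(-u_2,u_1)$.
\end{proof}

\section{Two solutions with the same initial velocity}\label{sec:two}

We can now state our result.

\begin{thm}\label{thm:main}
Let $2<p<\infty$. For suitable $\theta,L,H$, the domain $\Omega$ defined in \eqref{eq:Omega} admits two Yudovich solutions $u,\tilde u$ such that $u(0)=\tilde u(0)$, while $u(t)\ne\tilde u(t)$ along a sequence of times $t\to0^+$. Both solutions conserve energy and are bounded in $W^{1,p}(\Omega)\cap C^{0,1-2/p}(\overline\Omega)$. Their vorticities are continuous on $[0,1]\times\overline\Omega$.
\end{thm}

For the proof we need to know what happens near $C_k$ as $k\to\infty$. We say that we work \emph{in $k$-units} when $x$ is replaced by $x-x_k$, time is $s=t/t_k$, the vorticity is divided by $a_k$, the functions $f,\bar\psi,\psi_0,\Psi$ are divided by $U_k$, and $\phi$ is divided by $\alpha_kU_k$. We keep the same letters, and still write $J=e^{x/2}$. In these units $C_k=[0,1]\times[0,\pi]$, we normalize $\hat x=0$ on $C_k$, and
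\begin{equation}\label{eq:units}
\Psi=\psi_0+\alpha_k\phi,\qquad-\Delta\phi=J\omega,\qquad\dot\zeta=J^{-1}\nabla^\perp\Psi .
\end{equation}
Generation $k+j$ has vorticity at most $2^{-j}$, supported in $\{-4\le x+jL\le5\}$. By \eqref{eq:f}, the profile $f$ on $[-4,5]$ is the same for all $k\ge2$. As $L\to\infty$ it converges to $f_\infty=e^{-|\hat x|}$, in $C^1$ on each of $[-4,0]$, $[0,1]$ and $[1,5]$.

A \emph{model path of type} $\sigma\in\{1,2\}$ is a Lipschitz curve in $\{0<y<\pi/2\}$ along which $f(x)\sin y$ equals a constant $\kappa$ and, almost everywhere,
\[
\dot x=e^{-x/2}\sqrt{f(x)^2-\kappa^2}\cdot\begin{cases}\sigma&\text{if }0<x<1,\\1&\text{otherwise.}\end{cases}
\]
This equation is solved by separation of variables. Hence a model path is determined by its type and its position at one time, and depends continuously on this position and on $f$.

Let $\gamma_1,\gamma_2$ be the paths of the two types for the profile $f_\infty$, with $\kappa=1/2$ and $x(0)=-1/2$. They reach $x=0$ together at some time $\tau_0$, and cross the comb at height $\pi/6$. The path $\gamma_2$ leaves it at some time $\tau_0+\tau_1$, and $\gamma_1$ leaves it at time $\tau_0+2\tau_1$. We set $\tau=\tau_0+\tau_1/2$, and we fix $\tau_*$ and $\theta$ so that
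\begin{equation}\label{eq:theta}
\tau_0+\tau_1<\tau_0/\theta<\tau_*<\tau_0+2\tau_1,\qquad\gamma_2([0,\tau_*])\subset\{x<3/2\}.
\end{equation}
The first inequality says that fast particles of generation $k+1$ leave their comb before those of generation $k$ enter theirs.

We first identify the limit of the potentials. For $n\ge1$, let $\Gamma_n(\xi,\xi')$ be the Green function on $\R$ of the operator
\begin{equation}\label{eq:op}
-\frac{d^2}{d\xi^2}+n^2+\frac43n^2\sum_{j\in\mathbb Z}\delta_{jD}.
\end{equation}
By the maximum principle, $0\le\Gamma_n\le e^{-n|\xi-\xi'|}/(2n)$. For a function $\nu$ on $\R\times(0,\pi)$ with $|\nu J|\le Ce^{3|\hat x|/4}$, we define
\[
\Gamma[\nu](\zeta)=\frac2\pi\sum_{n\ge1}\sin(ny)\int\Gamma_n(\hat x,\hat x')\sin(ny')\,\nu(\zeta')J(\zeta')\,d\zeta' .
\]
Notice that $\Gamma[\nu]$ depends only on the image of the measure $\nu J\,d\zeta$ under the map $\zeta\mapsto(\hat x,y)$. In other words, moving vorticity along a lane does not affect it.

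\begin{lem}\label{lem:hom}
Let $k_i\to\infty$, and let $\omega^i\in\K$ be written in $k_i$-units. Along a subsequence, the following holds for every $s\in[0,\tau_*]$. The functions $\omega^i(s)$ converge locally weakly-$*$ to some $\bar\omega(s)$, and the potentials $\phi^i(s)$ converge to $\bar\phi(s)=\Gamma[\bar\omega(s)]$, locally in $C^1$ off the combs.
\end{lem}

\begin{proof}
The first claim follows from the definition of $\K$ by a diagonal argument. Fix $s$. By \eqref{eq:phi}, $\phi^i$ is bounded in $H^1$ on bounded sets, and it is locally bounded in $W^{2,p}$ off the combs. So it suffices to identify any weak limit $\bar\phi$. Since $\phi^i$ is constant on the plates, in each comb it is within $O(h_{k_i})$ in $L^2$ of a function of $y$ alone. Hence $\bar\phi$ is a function of $(\hat x,y)$.

We now use oscillating test functions, in the manner of Tartar. Let $\chi=v(\hat x)\sin(ny)$, with $v$ smooth and compactly supported. For a comb with parameter $h$, define $Y$ by $Y(0)=0$ and
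\[
Y'=\tfrac43\ \text{ on }\ \bigcup_j\big(2jh,(2j+1)h\big)\cup\big((2j+\tfrac54)h,(2j+\tfrac74)h\big),\qquad Y'=0\ \text{ elsewhere}.
\]
Then $Y(\pi)=\pi$, $|Y-y|\le h$, and $Y$ is constant on each plate. Near each comb that meets $\spt\chi$, we replace $y$ in the formula for $\chi$ by $y+(1-d/h)^+(Y-y)$, where $d$ is the distance from the comb. This produces functions $\chi^i\in\V$ that are uniformly Lipschitz and converge uniformly to $\chi$. In the comb $\nabla\chi^i=(0,Y'\de_y\chi)+o(1)$, while $\nabla\phi^i$ vanishes on $\{Y'=0\}$ except on a set of area $O(h)$. Passing to the limit in \eqref{eq:BS} we obtain
\[
\int_{\text{off the combs}}\nabla\bar\phi\cdot\nabla\chi+\frac43\int_{\text{combs}}\de_y\bar\phi\,\de_y\chi=\int\bar\omega\chi J .
\]
Therefore the $n$-th sine coefficient $w$ of $\bar\phi-\Gamma[\bar\omega]$ lies in the kernel of \eqref{eq:op}, and in particular $|w|''\ge|w|$. On the other hand, $|w(\xi)|\le Ce^{3|\xi|/4}$ by \eqref{eq:ratio} and \eqref{eq:phi}. Hence $w=0$.
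\end{proof}

Next we identify the limit of the trajectories. A particle might linger near the tip of a plate. To measure this, for a trajectory $\zeta(s)$ written in $k$-units we set
\[
Q(\zeta)=\int_0^{\tau_*}\big(1+|\nabla\phi(s,\zeta(s))|\big)\dist\big(x(s),\{0,1\}\big)^{-1/3}\,ds .
\]
For a Lagrangian solution, the invariance of $J\,d\zeta$, the Cauchy--Schwarz inequality and \eqref{eq:phi} bound the integral of $Q$ over the starting points, taken with respect to $\omega_k(0)J\,d\zeta$. Consequently,
\begin{equation}\label{eq:cheb}
\int_{\{Q>M\}}\omega_k(0)J\,d\zeta\le C/M\qquad\forall\,M>0 .
\end{equation}
So, in order to estimate the mean of a bounded function of the trajectories as $k\to\infty$, it is enough to examine sequences along which $Q$ stays bounded.

\begin{lem}\label{lem:paths}
In the situation of Lemma \ref{lem:hom}, let $\zeta_i:[0,\tau_*]\to R_{k_i}$ be trajectories with $\sup_iQ(\zeta_i)<\infty$. Then a subsequence converges uniformly to a curve $\zeta$ with the following properties.
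\begin{itemize}
\item[(i)] On any time interval in which it stays in $\{0<y<\pi/2\}$, the curve $\zeta$ is a model path. If $0<x(s)<1$ at some time $s$ of the interval, its type is that of the lane containing $\zeta_i(s)$ for large $i$.
\item[(ii)] If $\zeta([0,\tau])\subset\{x<1,\ 0<y<\pi/2\}$, then
\[
\frac{\psi_0(\zeta_i(\tau))-\psi_0(\zeta_i(0))}{\alpha_{k_i}}\longrightarrow-\int_{\{s\le\tau:\ x(s)<0\}}\nabla\bar\phi(s,\zeta(s))\cdot\dot\zeta(s)\,ds .
\]
\end{itemize}
\end{lem}

\begin{proof}
The curves $\zeta_i$ are uniformly Lipschitz by Lemma \ref{lem:vel}(i). By Fatou's lemma, any limit $\zeta$ spends zero time on the lines $x=0$ and $x=1$. Off the comb, $\nabla\Psi\to\nabla\bar\psi$ locally uniformly, by Lemmas \ref{lem:base} and \ref{lem:hom}. On a compact time interval in which $\zeta$ is interior to the comb, $\zeta_i$ stays in a single lane, of some type $\sigma$. There $\nabla^\perp\Psi=(\sigma\cos y,0)+o(1)$, by Lemma \ref{lem:vel}(ii) and \eqref{eq:halpha}. In particular, $\dot x>0$ almost everywhere while $0<y<\pi/2$, so that the comb is crossed at most once during such an interval. This proves (i).

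By \eqref{eq:units}, the quotient in (ii) equals
\[
-\int_0^\tau\big(J^{-1}\nabla\phi^i\cdot\nabla^\perp\psi_0\big)(s,\zeta_i(s))\,ds .
\]
The times at which $\zeta_i$ is within distance $r$ of the two lines contribute at most $Cr^{1/3}Q(\zeta_i)$. At the remaining times the integrand is bounded, for fixed $r$. It tends to $0$ inside the comb, by Lemma \ref{lem:vel}(ii), and to $\nabla\bar\phi\cdot\dot\zeta$ where $x<0$. We let $i\to\infty$ and then $r\to0$.
\end{proof}

We now define the filaments, which depend on two small numbers $\delta<\e$. We take $\e<1/100$ so small that
\begin{itemize}
\item the $\e$-neighborhoods of $\gamma_\sigma([0,\tau_*])$ lie in $\{-1<x<2,\ 0<y<\pi/2\}$;
\item the disks $B_{3\e}(\gamma_1(\tau))$ and $B_{3\e}(\gamma_2(\tau))$ are disjoint and interior to the comb.
\end{itemize}
By continuous dependence, if $\delta$ is small and $L$ is large then the following holds.
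\begin{itemize}
\item[(P)] Any model path of type $\sigma$ that is within $\delta$ of $\gamma_\sigma(\tau)$ at time $\tau$ extends to $[0,\tau_*]$. The two model paths, of types $1$ and $2$, that share its initial point stay within $\e/2$ of $\gamma_1$ and $\gamma_2$, respectively, on $[0,\tau_*]$.
\end{itemize}
Fix smooth nonzero functions $\beta_0:\R^2\to[0,1]$ and $\beta_1:\R\to[0,1]$, where $\beta_0$ is supported in $B_1$, and $\beta_1$ is $2$-periodic and supported within $1/20$ of the even integers. For large $k$ we set, in $k$-units,
\[
\eta_k^\sigma(\zeta)=J^{-1}\,\beta_0\Big(\frac{\zeta-\gamma_\sigma(\tau)}\delta\Big)\,\beta_1\Big(\frac y{h_k}-\sigma+\frac12\Big).
\]
Thus $0\le\eta_k^\sigma\le1$, and $\eta_k^\sigma$ is supported within $h_k/20$ of the midlines of the lanes of type $\sigma$. As $k\to\infty$,
\[
\int\eta_k^\sigma J\longrightarrow\mu:=\frac{\delta^2}2\int\beta_0\int_0^2\beta_1>0 .
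\]

\begin{defin}
A nonnegative function $\varrho(s,\zeta)$, supported in $\{-4\le x\le5\}$, \emph{has type} $\sigma$ if, for all $s\in[0,\tau_*]$,
\[
\Big|\int\varrho(s)J-\mu\Big|\le\e\mu,\qquad\int|\zeta-\gamma_\sigma(s)|\,\varrho(s,\zeta)J\,d\zeta\le\e\mu .
\]
We say that $\omega_k$ has type $\sigma$ if it does so in $k$-units.
\end{defin}

These conditions pass to weak-$*$ limits. Since $|\gamma_1(\tau)-\gamma_2(\tau)|\ge6\e$, a function of type $1$ and a function of type $2$ must differ at time $\tau$.

\begin{lem}\label{lem:type}
For all large $k$, if $\omega$ is a Lagrangian solution with $\omega_k(\tau t_k)=\eta_k^\sigma$, then $\omega_k$ has type $\sigma$.
\end{lem}

\begin{proof}
The mass $\int\omega_kJ$ is constant in time and tends to $\mu$. Take $k_i\to\infty$, and trajectories with bounded $Q$ that pass through $\spt\eta_{k_i}^\sigma$ at time $\tau$. By Lemma \ref{lem:paths}(i) and (P), each of their limits stays within $\e/2$ of $\gamma_\sigma$. We conclude by \eqref{eq:cheb}.
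\end{proof}

The following lemma computes, in the limit model, the sideways displacement caused by a change of type in the next generation. It also fixes the remaining parameters. None of the objects in its hypotheses depends on $H$.

\begin{lem}\label{lem:signal}
One can choose $\e,\delta,L,H$, in this order, so that \eqref{eq:L} and \textup{(P)} hold together with the following. Let $\nu=\sum_{j\ge1}\nu_j$, where $|\nu_j(s,\zeta)|\le2^{-j}$ and $\nu_j$ is supported in $\{-4\le x+jL\le5\}$. Assume that
\[
\nu_1(s,\zeta)=\tfrac12(\varrho_2-\varrho_1)(s/\theta,\zeta+Le_1)\qquad\text{for }s\le\theta\tau_*,
\]
where $0\le\varrho_\sigma\le1$ has type $\sigma$. Then, for every model path $\zeta$ that stays within $\e$ of $\gamma_1$ on $[0,\tau_*]$, the number
\[
\mathcal I=-\int_{\{x(s)<0\}}\nabla\Gamma[\nu(s)](\zeta(s))\cdot\dot\zeta(s)\,ds
\]
satisfies $|\mathcal I-\frac{\sqrt3}2H|\le H/10$.
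\end{lem}

\begin{proof}
In this proof $o(1)$ refers to $L\to\infty$ with $\e,\delta$ fixed, and the constants in $O(\cdot)$ do not depend on $\e,\delta,L$. Set
\[
q(\xi)=e^{-\xi}-\tfrac25e^{-|\xi|},\qquad P(\zeta)=q(\hat x)\sin y,\qquad P^*(\zeta)=q(-\hat x)\sin y .
\]
Let $w$ be the positive element of the kernel of \eqref{eq:op}, for $n=1$, that decays at $+\infty$ and has $w(0)=3/5$. Since $0<w(D)\le w(0)$, we have $w'(0^+)=-\frac35+o(1)$. The jump condition $w'(0^+)-w'(0^-)=\frac43w(0)$ then gives
\[
w(\xi)=(1+o(1))e^{-\xi}-(\tfrac25+o(1))e^{\xi}\qquad\text{on }(-D,0).
\]
In particular $w\to q$ locally. The solution that decays at $-\infty$ is $w(-D-\xi)$, and the Wronskian of the two is $2e^D(1+o(1))$. Hence
\[
e^D\,\Gamma_1(\xi,\xi'-D)\to\tfrac12q(\xi)q(-\xi'),
\]
together with the $\xi$-derivative, uniformly for $-1\le\xi<0$ and $|\xi'|\le4$.

For $-1\le\xi<0$ and $\xi'\le4-D$, the bound on $\Gamma_n$ and its equation give
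\[
n\Gamma_n+|\de_\xi\Gamma_n|=O(e^{-n|\xi-\xi'|}).
\]
Moreover $J=O(e^{-jL/2})$ on $\spt\nu_j$. So the terms with $n\ge2$ or $j\ge2$ contribute $o(e^{-L/2-D})$ to $\nabla\Gamma[\nu]$. Since $P^*$ is Lipschitz, the definition of type gives
\[
\int P^*\varrho_\sigma(s)J=\mu\big(P^*(\gamma_\sigma(s))+O(\e)\big).
\]
Writing $m(s)=P^*(\gamma_2(s))-P^*(\gamma_1(s))$, we find, for $-1\le x<0$ and $s\le\theta\tau_*$,
\[
\nabla\Gamma[\nu(s)]=\frac{\mu e^{-L/2-D}}{2\pi}\Big(m(s/\theta)\nabla P+O(\e)+o(1)\Big).
\]
The path $\zeta$ reaches $x=0$ at time $\tau_0+O(\e)$, which is less than $\theta\tau_*$ for small $\e$. While both $\zeta$ and $\gamma_1$ are in $\{x<0\}$, we have $\dot\zeta=\dot\gamma_1+O(\e)+o(1)$. Therefore
\[
\mathcal I=\frac{\mu e^{-L/2-D}}{2\pi}\big(c_0+O(\e)+o(1)\big),\qquad c_0=-\int_0^{\tau_0}m(s/\theta)\,\frac d{ds}P(\gamma_1(s))\,ds .
\]
Along $\gamma_1$ and $\gamma_2$ we have $\sin y=\frac12e^{|\hat x|}$, and thus
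\[
P=\tfrac12e^{2\max\{-\hat x,0\}}-\tfrac15,\qquad P^*=\tfrac12e^{2\max\{\hat x,0\}}-\tfrac15 .
\]
So $P(\gamma_1(s))$ has negative derivative on $(0,\tau_0)$. The function $m$ vanishes on $[0,\tau_0+\tau_1]$ and is positive on $(\tau_0+\tau_1,\tau_*]$. By \eqref{eq:theta}, $c_0>0$. It remains to take $\e$ small, then $\delta$ small, then $L$ large, and
\[
H=\frac{c_0\,\mu\,e^{-L/2-D}}{\pi\sqrt3}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The parameters, and hence the domain, are now fixed. We first show that a change of type is passed on from one generation to the previous one.

\begin{prop}\label{prop:domino}
The following holds for all large $k$. Let $\omega,\tilde\omega$ be Lagrangian solutions such that
\begin{itemize}
\item[(a)] $\omega_l(0)=\tilde\omega_l(0)$ for all $l\le k$;
\item[(b)] $\omega_k(\tau t_k)=\eta_k^1$ and, for each $l<k$, either $\omega_l=0$ or $\omega_l(\tau t_l)=\eta_l^1$;
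\item[(c)] $\omega_{k+1}$ has type $1$ and $\tilde\omega_{k+1}$ has type $2$.
\end{itemize}
Then $\tilde\omega_k$ has type $2$.
\end{prop}

\begin{proof}
Suppose that there are counterexamples along a sequence $k\to\infty$. We apply Lemma \ref{lem:hom} to both sequences of solutions. Let $\nu_j$, for $j\in\mathbb Z$, be the limit of $\tilde\omega_{k+j}-\omega_{k+j}$ in $k$-units.

\emph{Step 1.} We claim that $\Gamma[\nu_j(s)]=0$ for $j\le0$ and $s\le\tau$. Fix $j\le0$, let $l=k+j$, and work in $l$-units. Consider pairs of trajectories, one for each solution, that start from the same point of $\spt\omega_l(0)$ and have bounded $Q$. Let $\zeta,\tilde\zeta$ be their limits along a subsequence.

By (b), (P) and Lemma \ref{lem:paths}(i), $\zeta$ is a model path of type $1$ within $\e/2$ of $\gamma_1$. Likewise, $\tilde\zeta$ is one of the two model paths with the same initial point. These curves coincide until they enter the comb, and afterwards they stay inside it, at the same height, at least until time $\tau$. So they have the same $(\hat x,y)$ on $[0,\tau]$.

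A time $s\le\tau$ in $k$-units is the time $\theta^{|j|}s\le\tau$ in $l$-units. By (a) and \eqref{eq:cheb}, the image of $\nu_j(s)J\,d\zeta$ under $\zeta\mapsto(\hat x,y)$ is zero. This proves the claim.

\emph{Step 2.} We now take $j=0$, and call $\zeta_k\to\zeta$ and $\tilde\zeta_k\to\tilde\zeta$ the trajectories just considered. By Step 1, for $s\le\tau$ the two limit potentials differ by $\Gamma[\sum_{j\ge1}\nu_j]$. By (c), this sum satisfies the hypotheses of Lemma \ref{lem:signal}. We apply Lemma \ref{lem:paths}(ii) to both sequences and subtract. Recalling \eqref{eq:halpha} and writing $h=h_k$, we obtain
\begin{equation}\label{eq:shift}
\psi_0(\tilde\zeta_k(\tau))-\psi_0(\zeta_k(\tau))=(\lambda+o(1))\,h,\qquad\Big|\lambda-\frac{\sqrt3}2\Big|\le\frac1{10}.
\end{equation}

\emph{Step 3.} Let $\bar y$ be the common height of $\zeta(\tau)$ and $\tilde\zeta(\tau)$, so that $|\bar y-\pi/6|\le\e/2$. The point $\zeta_k(\tau)$ belongs to $\spt\eta_k^1$. Hence it is within $h/20$ of the midline of a lane with even index $n$, and Lemma \ref{lem:vel}(ii) gives
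\[
\Big|\frac{\psi_0(\zeta_k(\tau))-\sin(nh)}{h\cos\bar y}-\frac12\Big|\le\frac1{20}+o(1).
\]
Since $\frac45<\lambda/\cos\bar y<\frac65$, it follows from \eqref{eq:shift} that, for large $k$,
\begin{equation}\label{eq:lane}
\frac54<\frac{\psi_0(\tilde\zeta_k(\tau))-\sin(nh)}{h\cos\bar y}<\frac74 .
\end{equation}
The point $\tilde\zeta_k(\tau)$ lies in some lane $n'$, at height less than $\pi/2$ and at distance bounded below from its ends. By Lemma \ref{lem:vel}(ii), the value of $\psi_0$ there is between $\sin(n'h)$ and $\sin((n'+1)h)$, up to $o(h)$. Thus \eqref{eq:lane} forces $n'=n+1$, which is odd.

By Lemma \ref{lem:paths}(i), $\tilde\zeta$ has type $2$, and by (P) it stays within $\e/2$ of $\gamma_2$. This holds for all limits of pairs with bounded $Q$, and the mass of $\tilde\omega_k$ tends to $\mu$. By \eqref{eq:cheb}, $\tilde\omega_k$ has type $2$ for large $k$, a contradiction.
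\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k_0\ge k_*$ so large that, for all $k\ge k_0$, Lemma \ref{lem:type} and Proposition \ref{prop:domino} apply, $\tau_*t_k\le1$, and $\psi_0\ge3U_k/8$ on $\spt\eta_k^\sigma$. The last condition can be met by Lemma \ref{lem:base}.

By Proposition \ref{prop:exist} there is a Lagrangian solution $\omega$ such that
\[
\omega_k=0\quad\text{for }k<k_0,\qquad\omega_k(\tau t_k)=\eta_k^1\quad\text{for }k\ge k_0 .
\]
Moreover, $\psi_0\ge U_k/4$ on $\spt\omega_k(0)$. By Lemma \ref{lem:type}, $\omega_k$ has type $1$ for every $k\ge k_0$.

For each $K>k_0$, Proposition \ref{prop:exist} gives another Lagrangian solution $\omega^K$, with
\[
\omega^K_k(0)=\omega_k(0)\ \text{ for }k<K,\qquad\omega^K_K(\tau t_K)=\eta_K^2,\qquad\omega_k^K=0\ \text{ for }k>K .
\]
By Lemma \ref{lem:type}, $\omega^K_K$ has type $2$. Applying Proposition \ref{prop:domino} for $k=K-1,K-2,\dots,k_0$, we find that $\omega^K_k$ has type $2$ for all $k_0\le k\le K$.

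Along a subsequence, $\omega^K$ converges in $\K$ to some $\tilde\omega$. As in the proof of Proposition \ref{prop:exist}, the flows converge uniformly on each $\spt\omega_k(0)$. Hence $\tilde\omega$ is a Lagrangian solution with $\tilde\omega(0)=\omega(0)$, and $\tilde\omega_k$ has type $2$ for every $k\ge k_0$. In particular,
\[
\tilde\omega(\tau t_k)\ne\omega(\tau t_k)\qquad\forall\,k\ge k_0 .
\]
Let $u$ and $\tilde u$ be the corresponding Yudovich solutions, given by Proposition \ref{prop:euler}. Both are built from the same $\psi_0$ through \eqref{eq:BS}, so $u(0)=\tilde u(0)$. Their vorticities differ at the times $\tau t_k\to0$, and the remaining properties are those listed in Proposition \ref{prop:euler}.
\end{proof}

\begin{rem}
Restricting $u$ and $\tilde u$ to the perforated sector, one obtains an example with nonnegative vorticity. On the other hand, if the origin and all but finitely many holes are filled in, $\Omega$ becomes smooth and Yudovich's theorem applies. The loss of uniqueness is therefore due only to the accumulation of the holes.
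\end{rem}

\begin{thebibliography}{99}

\bibitem{AN1} S. Agrawal and A. R. Nahmod. Uniqueness of the 2D Euler equation on a corner domain with non-constant vorticity around the corner. \emph{Nonlinearity} 35, 2022.

\bibitem{AN2} S. Agrawal and A. R. Nahmod. Uniqueness of the 2D Euler equation on rough domains. Preprint, 2023.

\bibitem{BDT} C. Bardos, F. Di Plinio, and R. Temam. The Euler equations in planar nonsmooth convex domains. \emph{J. Math. Anal. Appl.} 407, 2013.

\bibitem{BCK} E. Bru\`e, M. Colombo, and A. Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. Preprint, 2024.

\bibitem{Dep} N. Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris} 337, 2003.

\bibitem{DT} F. Di Plinio and R. Temam. Grisvard's shift theorem near $L^\infty$ and Yudovich theory on polygonal domains. \emph{SIAM J. Math. Anal.} 47, 2015.

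\bibitem{GM} J. B. Garnett and D. E. Marshall. \emph{Harmonic Measure}. Cambridge University Press, 2005.

\bibitem{GVL} D. G\'erard-Varet and C. Lacave. The two-dimensional Euler equations on singular domains. \emph{Arch. Ration. Mech. Anal.} 209, 2013.

\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem{HZ1} Z. Han and A. Zlato\v s. Euler equations on general planar domains. \emph{Ann. PDE} 7, 2021.

\bibitem{HZ2} Z. Han and A. Zlato\v s. Uniqueness of positive vorticity solutions to the 2D Euler equations on singular domains. \emph{Arch. Ration. Mech. Anal.} 247, 2023.

\bibitem{Kato} T. Kato. On classical solutions of the two-dimensional non-stationary Euler equation. \emph{Arch. Ration. Mech. Anal.} 25, 1967.

\bibitem{Lac} C. Lacave. Uniqueness for two-dimensional incompressible ideal flow on singular domains. \emph{SIAM J. Math. Anal.} 47, 2015.

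\bibitem{LMW} C. Lacave, E. Miot, and C. Wang. Uniqueness for the two-dimensional Euler equations on domains with corners. \emph{Indiana Univ. Math. J.} 63, 2014.

\bibitem{LZ} C. Lacave and A. Zlato\v s. The Euler equations in planar domains with corners. \emph{Arch. Ration. Mech. Anal.} 234, 2019.

\bibitem{LS} G. P. Leonardi and G. Saracco. Two examples of minimal Cheeger sets in the plane. \emph{Ann. Mat. Pura Appl.} 197, 2018.

\bibitem{Lor} E. N. Lorenz. The predictability of a flow which possesses many scales of motion. \emph{Tellus} 21, 1969.

\bibitem{MP} C. Marchioro and M. Pulvirenti. \emph{Mathematical Theory of Incompressible Nonviscous Fluids}. Springer, 1994.

\bibitem{Tao} T. Tao. Finite time blowup for an averaged three-dimensional Navier--Stokes equation. \emph{J. Amer. Math. Soc.} 29, 2016.

\bibitem{Tay} M. E. Taylor. Incompressible fluid flows on rough domains. In \emph{Semigroups of Operators: Theory and Applications}. Birkh\"auser, 2000.

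\bibitem{Vis} M. Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. Preprints, 2018.

\bibitem{Wol} W. Wolibner. Un th\'eor\`eme sur l'existence du mouvement plan d'un fluide parfait, homog\`ene, incompressible, pendant un temps infiniment long. \emph{Math. Z.} 37, 1933.

\bibitem{Yud} V. I. Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3, 1963.

\end{thebibliography}

\end{document}
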